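\documentclass[12pt]{amsart}

\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}
\renewcommand{\phi}{\varphi}

\title[Sub-Weyl bounds over number fields]{Sub-Weyl bounds for twists of $GL(2)$ $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sub-Weyl bound for $L(1/2,\pi\otimes\chi)$, where $\pi$ is a cusp form on $GL(2)$ over an arbitrary number field and $\chi$ runs over all Hecke characters unramified outside a fixed finite set of places.
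\end{abstract}

\maketitle

\section{Introduction}

The Weyl bound $L(1/2+it,f)\ll t^{1/3+\varepsilon}$ for a cusp form $f$ of full level is due to Good \cite{Go}, and a second proof was found by Jutila \cite{Ju}. Going below the exponent $1/3$ proved difficult. Munshi \cite{Mu} put forward the exponent $1/3-1/1200$ in a preprint of 2018. Holowinsky, Munshi and Qi \cite{HMQ} obtained a saving for all but the longest sums in the approximate functional equation, and Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} then reached $1/3-1/174$. These results concern the $t$-aspect over $\mathbb{Q}$. For twists by characters modulo a high power of a prime, the Weyl bound was obtained by Blomer and Mili\'cevi\'c \cite{BM} (see \cite{GLuQ} for a hybrid version).

Over a general number field less is known. After the work of Venkatesh \cite{Ve} and Michel and Venkatesh \cite{MV}, bounds of Burgess type for $L(1/2,\pi\otimes\chi)$ were given by Wu \cite{Wu} and Yang \cite{Ya}, the latter with the exponent $3/8$ in the analytic conductor $C(\chi)$. The exponent $1/3$ was reached recently by Gao, Li and Qi \cite{GLiQ}, for unramified $\pi$ and $\chi$ over imaginary quadratic fields of class number one. In this paper we go below the Weyl exponent over every number field, and we allow the conductor to grow in any manner at any fixed collection of real, complex and finite places.

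\begin{theorem}
\label{mthm}
Let $F$ be a number field and let $S$ be a finite set of places of $F$ containing the infinite ones. There is a $\delta=\delta(F,S)>0$ with the following property. For every unitary cuspidal automorphic representation $\pi$ of $GL(2,\mathbb{A}_F)$ and every unitary Hecke character $\chi$ unramified outside $S$,
\begin{align*}
L\left(\tfrac12,\pi\otimes\chi\right)\ll_{\pi,S} C(\chi)^{\frac13-\delta}.
\end{align*}
\end{theorem}

There is no condition on the level, the central character or the infinity type of $\pi$. We record two special cases.

\begin{corollary}
For every number field $F$ there is a $\delta>0$ such that, for all $\pi$ as above,
$$
L\left(\tfrac12+it,\pi\right)\ll_\pi (1+|t|)^{[F:\mathbb{Q}]/3-\delta}.
$$
\end{corollary}

\begin{corollary}
Let $E$ be a quadratic field and let $f$ be a cuspidal newform over $\mathbb{Q}$ which is not induced from $E$. Let $g$ run over the newforms of a fixed level which are induced from Hecke characters of $E$, and let $k\geq 1$ be the weight or the spectral parameter of $g$. Then for some $\delta>0$
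$$
L\left(\tfrac12+it,f\times g\right)\ll (k+|t|)^{2/3-\delta}.
$$
\end{corollary}

For the first we take $\chi=|\cdot|^{it}$, and for the second we let $\pi$ be the base change of $f$ to $E$. The second is a sub-Weyl bound in the weight and spectral aspects for $L$-functions of degree four. It should be compared with the exponent $2/3$ which Blomer, Jana and Nelson \cite{BJN} obtained for forms of full level.

Our proof is by contradiction and gives no numerical value of $\delta$. So it does not compete with \cite{HMSS} in the case treated there. It also says nothing about characters of large prime conductor, or about the Voronoi barrier for $\sum_{n\leq x}\lambda_f(n)$ mentioned in \cite{Mu}.

We start from the period integral of \cite{Ve}, \cite{MV}. We thicken the cycle and apply the Cauchy inequality, in the spirit of the relative trace arguments of \cite{Ne}. This removes the cusp form and leaves an explicit sum over $S$-integral matrices, whose trivial estimate gives exactly the Weyl bound. When the entries of the matrices are unbalanced we find cancellation by Weyl differencing, as in \cite{HMQ}. When they are balanced there are no progressions along which to difference. We then write each matrix as a product of two, which produces a bilinear form with a kernel familiar from Jutila's method. The main point is that Vinogradov's method (see \cite[\S 8.5]{IK}) can be applied to this form even though the variables have no additive structure. It is enough that they are evenly spread at some small polynomial scale, and the argument is the same over every local field.

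\section{The set-up}

We enlarge $S$ so that it contains the primes dividing the different, and so that the ring $\OO$ of $S$-integers is principal. Put $F_S=\prod_{v\in S}F_v$. Let $|\cdot|_v$ extend the usual absolute value of $\mathbb{R}$ or $\mathbb{Q}_p$, let $n_v$ be the local degree, and let $n=\sum_{v\in S}n_v$. For $x\in F_S$ we write
$$
|x|=\max_v|x|_v,\qquad \|x\|_v=|x|_v^{n_v},\qquad \|x\|=\prod_v\|x\|_v.
$$
For a vector or a matrix, $|\cdot|$ is the maximum over the entries. Let $\psi=\prod\psi_v$ be the standard additive character.

A \emph{box} is a product of balls, one for each place and coordinate. We use the following standard facts freely. A box in $F_S$ of volume $Y$ contains $O(1+Y)$ points of $\OO$, and $O(Y)$ non-zero points if it is centred at the origin. It contains a fundamental domain for $\OO$ once $Y$ exceeds a constant. Any $x\in F_S^\times$ can be multiplied by a unit so that $|x|_v\asymp\|x\|^{1/n}$ for all $v$.

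We also recall two facts about oscillatory integrals. A \emph{test function} is compactly supported, of class $C^{100}$ at the infinite places and locally constant at the finite ones.

\begin{Lemma}
\label{lemma:osc}
Let $v\in S$.

(i) Let $P$ be a polynomial over $F_v$ of bounded degree in a bounded number of variables, having a non-constant coefficient of size $M$. The integral of $\psi_v(P)$ over a box about the origin with radii $\asymp 1$ is $O(M^{-\eta})$, for some $\eta>0$.

(ii) Let $h'$ run over a bounded family of power series on a fixed ball, and let $B$ run over a bounded family of test functions supported in a fixed smaller ball. If $|h'|+|h''|\gg1$ on the support of $B$, then $\int\psi_v(\lambda h)B\ll(1+|\lambda|_v)^{-n_v/2}$. If $|h''|\gg 1$ there, then for $|\lambda|_v\geq1$
$$
\int\psi_v(\lambda h)B=\|\lambda\|_v^{-1/2}\Bigl(\sum_{h'(x)=0}\frac{\epsilon(\lambda h''(x))B(x)}{\|h''(x)\|_v^{1/2}}\,\psi_v(\lambda h(x))+O(|\lambda|_v^{-1})\Bigr),
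$$
where $\epsilon$ has modulus one and depends only on the square class of its argument.
\end{Lemma}

\begin{proof}
On taking traces, (i) reduces to the case of $\mathbb{R}$ or $\mathbb{Q}_p$, for which see \cite[Chapters 1, 2]{ACK}. Part (ii) is the principle of stationary phase. See \cite[\S 7.7]{Ho} and \cite{He}.
\end{proof}

For $u$ in a fixed neighbourhood of $0$ we have $\chi_v(\exp u)=\psi_v(\tau_vu)$ with some $\tau_v\in F_v$. Put $T_v=\tau_v$ if $|\tau_v|_v\geq1$, and $T_v=1$ otherwise. Then $T=(T_v)\in F_S^\times$ satisfies
$$
C:=\|T\|\asymp C(\chi),
$$
and we may assume that $C$ is large. Fix a smooth function $w=\prod w_v\geq0$ on $F_S$ with $w(1)>0$, supported in a sufficiently small neighbourhood of $1$. We call an element \emph{near $1$} if its distance from $1$ is at most a bounded multiple of the size of this neighbourhood. Logarithms and square roots of such elements are given by the usual series.

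Write $\ba(y)=\mathrm{diag}(y,1)$, and let $\bn(x)$, $\bar\bn(x)$ be the upper and lower unipotent matrices. For a smooth vector $\phi\in\pi$ and $X\in F_S^\times$ we set
$$
\mathcal{P}(X)=\iint_{F_S^2}\phi\left(\ba(X)\bn(x)\ba(y^2/T)\right)\chi(x)w(x)w(y)\dd x\dd y.
$$
Implied constants may depend on $F$, $S$ and $\pi$.

\begin{Lemma}
\label{lemma:period}
For some $\phi$ in a finite set independent of $\chi$ we have
$$
L\left(\tfrac12,\pi\otimes\chi\right)\ll 1+C^{1/2}\log C\;\sup_X|\mathcal{P}(X)|,
$$
where $X$ is subject to $C^{-21/20}\leq\|X\|\leq C^{21/20}$ and $|X|_v\asymp\|X\|^{1/n}$.
\end{Lemma}

\begin{proof}
Take $\phi$ factorisable, equal to the newvector outside $S$, and given at $v\in S$ by a function $f_v\in C_c^\infty(F_v^\times)$ in the Kirillov model. We have $\ba(X)\bn(x)\ba(y)=\ba(Xx)\bn(1)\ba(y/x)$. So the theory of the Hecke integral \cite{JL} gives
$$
\Bigl|\int_{\OO^\times\backslash F_S^\times}\mathcal{P}(X)\chi(X)\dd^\times X\Bigr|\asymp\bigl|L^S(\tfrac12,\pi\otimes\chi)\bigr|\prod_{v\in S}|Z_v|,
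$$
where
$$
Z_v=\iiint w_v(x)w_v(y)f_v(zy^2/x)\chi_v(z)\psi_v(T_vz)\dd^\times z\dd x\dd y.
$$
The Euler factors at the finite places of $S$ are $O(1)$.

If $|T|_v$ exceeds a large constant, take $f_v(z)=w_v(-z)$. With $z=-\exp u$ the phase is $T_v(u-\exp u)$, and Lemma~\ref{lemma:osc} gives $|Z_v|\asymp\|T\|_v^{-1/2}$. The remaining pairs $(\chi_v,T_v)$ lie in a compact set. For each pair in it, $Z_v$ is the integral of $f_v\chi_v$ against the Fourier transform of a non-zero function, so $Z_v\neq0$ for some $f_v$. Hence finitely many $f_v$ suffice to make $|Z_v|\gg1$.

Finally, cusp forms decay rapidly, so $\mathcal{P}(X)\ll_A(\|X\|/C)^{-A}$. Multiplying on the left by the Weyl element we get in the same way $\mathcal{P}(X)\ll_A(C\|X\|)^{A}$. This truncates the integral over $X$ to a set of measure $O(\log C)$.
\end{proof}

Let $\mathfrak{n}$ be the conductor of $\pi$ outside $S$, and let $\Gamma\subset SL(2,\OO)$ be the principal congruence subgroup of level $\mathfrak{n}$. Put $\Gamma_X=\ba(X)^{-1}\Gamma\ba(X)$. Its elements are written
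$$
\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad a,d\in\OO,\quad b\in X^{-1}\OO,\quad c\in X\OO.
$$

\begin{Lemma}
\label{lemma:cauchy}
Let $0\leq\theta\leq1$, and choose $R\in F_S^\times$ with $|R|_v\asymp|T|_v^\theta$ for all $v$. Then
$$
|\mathcal{P}(X)|^2\ll C^{-\theta}\Bigl|\sum_{\gamma\in\Gamma_X}I(\gamma)\Bigr|,
$$
where $I=\prod_{v\in S}I_v$ and
$$
I_v(\gamma)=\int_{F_v}\chi_v\Bigl(\frac{x}{\gamma x}\Bigr)B_v\Bigl(x,\gamma x,cx+d,\frac cR\Bigr)\dd x.
$$
Here $B_v$ belongs to a fixed finite set of test functions, and vanishes unless its first three arguments are near $1$.
\end{Lemma}

\begin{proof}
At an infinite place we cut off a fundamental solution of a high power of the Laplacian. This expresses the Dirac mass at $0$ as $\kappa+\Delta^l\kappa'$ with test functions $\kappa$, $\kappa'$. At a finite place $\phi$ is fixed by $\bar\bn(z)$ for all small $z$. Since $|R/T|\ll1$, it follows that $\phi$ is a sum of $O(1)$ vectors
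$$
\int_{F_S}\kappa(z)\,\pi(\bar\bn(zR/T))\phi'\dd z,
$$
where $\kappa$ is a fixed factorisable test function and $\phi'$ is a bounded multiple of a fixed derivative of $\phi$. The function $\Phi(g)=\phi'(\ba(X)g\ba(1/T))$ on $G=SL(2,F_S)$ is $O(1)$ and is left invariant under $\Gamma_X$.

Use the coordinates $g=\bn(x)\,\mathrm{diag}(y,1/y)\,\bar\bn(u)$, in which the Haar measure is $\|y\|^{-3}\dd x\dd y\dd u$. As $\ba(1/T)\bar\bn(zR/T)=\bar\bn(zR)\ba(1/T)$, the contribution of the above vector to $\mathcal{P}(X)$ is
$$
\|R\|^{-1}\int_G\Phi(g)\mathcal{K}(g)\dd g,\qquad \mathcal{K}(g)=\chi(x)U(x,y,u/R).
$$
Here $U$ is a fixed factorisable test function, which includes the central character at $y$. We fold the integral onto $\Gamma_X\backslash G$, whose volume does not depend on $X$, apply the Cauchy inequality and unfold. So the square of its absolute value is
$$
\ll\|R\|^{-2}\sum_{\gamma\in\Gamma_X}\int_G\mathcal{K}(g)\overline{\mathcal{K}(\gamma g)}\dd g.
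$$
With $j=cx+d$, the coordinates of $\gamma g$ are $(\gamma x,\;y/j,\;u+cy^2/j)$. The lemma follows with
\[
B_v(x,x',j,s)=\iint U_v(x,y,z)\overline{U_v(x',y/j,z+sy^2/j)}\,\|y\|_v^{-3}\dd y\dd z.\qedhere
\]
\end{proof}

The cusp form has now disappeared. The remaining sections deal with the sum of the $I(\gamma)$.

\section{The off-diagonal}

We first estimate the sum in absolute value. Put $x'=\gamma x$ and $j=cx+d$. Then
\begin{align}
\label{entries}
a=cx'+\frac1j,\qquad d=j-cx,\qquad b=jx'-\frac xj-cxx'.
\end{align}
So if $I(\gamma)\neq0$, the entries of $\gamma$ are $\ll1+|c|_v\ll|R|_v$ at every place $v$.

\begin{Lemma}
\label{lemma:local}
We have $I_v(\gamma)\ll(1+|Tb|_v+|Tc|_v)^{-n_v/2}$.
\end{Lemma}

\begin{proof}
We may assume that $T_v=\tau_v$ and $(b,c)\neq(0,0)$, as otherwise the bound is trivial. The phase is $T_vf(x)$ with $f=\log(x/x')$, and
\begin{align}
\label{derivs}
f'=\frac1x-\frac1{j^2x'}=\frac{acx^2+2bcx+bd}{xj^2x'},\qquad f''=\frac{2c}{j^3x'}-\Bigl(\frac1x+\frac1{j^2x'}\Bigr)f'.
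\end{align}
Suppose $|c|_v\leq1$. By \eqref{entries} we have $b=xx'(jf'-c)$. Hence $|f'|+|f''|\asymp|b|_v+|c|_v$, and Lemma~\ref{lemma:osc} applies to $f$ divided by the larger of $b$ and $c$.

Suppose $|c|_v>1$. We take $j$ as the variable of integration and write the phase as $(T_v/c)h(j)$. Then $h'=f'$, and $h''=f''/c$ is close to $2$. Lemma~\ref{lemma:osc} gives $I_v\ll\|c\|_v^{-1}\|T/c\|_v^{-1/2}$, as required.
\end{proof}

Put $D=\exp(\log C/\sqrt{\log\log C})$.

\begin{Lemma}
\label{lemma:trivial}
The terms with $abcd=0$ contribute
$$
\ll1+(\|X\|+\|X\|^{-1})C^{-1/2}
$$
to $\sum|I(\gamma)|$. For $0<Y\ll1$, the terms with $abcd\neq0$ and $|c|_v\leq Y|R|_v$ for some $v$ contribute
$$
\ll DC^{-1/2}\bigl(Y\|R\|^2\bigr)^{3/4}.
$$
\end{Lemma}

\begin{proof}
If $c=0$, then by \eqref{entries} $d$ is a unit near $1$, so there are $O(1)$ choices for it, and $|b|\ll1$. The number of $b\in X^{-1}\OO$ with $|Tb|_v\leq2^{k_v}$ for all $v$ is $O(1+\|X\|C^{-1}\prod2^{k_vn_v})$. Applying Lemma~\ref{lemma:local} and summing over $1\leq 2^{k_v}\ll|T|_v$ we get $O(1+\|X\|C^{-1/2})$. If $b=0$, then $a=jx'/x$ is a unit near $1$ and $|c|\ll1$. The same argument applies with $X^{-1}$ in place of $X$. If $ad=0$, then $c\in X\OO^\times$ and $|c|_v\asymp1$ for all $v$, which leaves $O(1)$ matrices.

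Now let $abcd\neq0$, and fix $bc\in\OO$. The ideals generated by $a$ and $c/X$ divide $bc+1$ and $bc$ respectively. By the product formula $|a|_v$ and $|c|_v$ lie between $C^{-O(1)}$ and $C^{O(1)}$. So each ideal has $(\log C)^{O(1)}$ admissible generators, and by the divisor bound there are $O(D)$ matrices. Each has $I(\gamma)\ll C^{-1/2}\|bc\|^{-1/4}$. The element $bc$ lies in one of $O(1)$ boxes about the origin of volume $O(Y\|R\|^2)$. Summing dyadically at each place we obtain the second bound.
\end{proof}

\begin{Lemma}
\label{lemma:far}
If $C^{1/2}\leq\|X\|^{\pm1}\leq C^{21/20}$, then $|\mathcal{P}(X)|^2\ll C^{-9/20}$.
\end{Lemma}

\begin{proof}
Take $C^\theta=\|X\|^{\pm1}C^{-1/20}$ in Lemma~\ref{lemma:cauchy}. As $\|b\|,\|c\|\ll C^\theta$, only the terms with $bc=0$ survive. Now use Lemma~\ref{lemma:trivial}.
\end{proof}

\begin{remark}
For the other $X$, the choice $\theta=1/3$ gives $|\mathcal{P}(X)|^2\ll DC^{-1/3}$. So we have already proved the Weyl bound $C^{1/3+\varepsilon}$. To pass it we take $\theta$ a little larger, and then any power saving in the off-diagonal is enough.
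\end{remark}

\section{Stationary phase analysis}

From now on we suppose that Theorem~\ref{mthm} is false. In this section we deduce that a certain exponential sum has essentially no cancellation (Proposition~\ref{prop-1}).

For each $i$ there is a $\pi$ for which the bound fails with $\delta=1/i$, and it fails for characters of arbitrarily large conductor. So there is a sequence of pairs $(\pi,\chi)$ along which
$$
C\to\infty,\qquad |L(\tfrac12,\pi\otimes\chi)|\geq C^{1/3}/H,\qquad D\leq H=C^{o(1)}.
$$
Only finitely many constants in the argument depend on $\pi$, the norm of $\mathfrak{n}$ among them. We take $C$ so large that these are all at most $\log C$. We pass to subsequences without comment.

\begin{remark}[Notation]
We write $A\lea B$ if $|A|\leq C^{o(1)}B$ along the sequence, uniformly in any other variables, and $A\approx B$ if $A\lea B\lea A$. The letter $\eta$ stands for a positive constant, fixed along the sequence, which may change from line to line. A function is \emph{slowly varying} in a variable if its supremum and its Lipschitz constant in that variable are both $\lea1$.
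\end{remark}

By Lemmas~\ref{lemma:period} and~\ref{lemma:far} there is an $X$ with $|\mathcal{P}(X)|\geq C^{-1/6}H^{-2}$ and $C^{-1/2}\leq\|X\|\leq C^{1/2}$. We may assume that
$$
\|X\|\approx C^{\xi},\qquad |X|_v\approx C^{\xi/n},\qquad |T|_v\approx C^{t_v}
$$
with constants $\xi$ and $t_v\geq0$. Let $S_1$ be the set of places with $t_v>0$. It is not empty, since $\sum n_vt_v=1$.

Apply Lemma~\ref{lemma:cauchy} with $C^\theta=C^{1/3}H^8$, and denote by $R_0$ the corresponding element $R$. We get $|\sum I(\gamma)|\geq H^3$. By Lemma~\ref{lemma:trivial}, the terms with $abcd=0$, and those with $|c|_v\leq H^{-20}|R_0|_v$ for some $v$, contribute at most $H$ in absolute value. Take a smooth dyadic partition of unity in each $|c|_v$. It follows that there are an $R\in F_S^\times$ with $|R|_v\approx|T|_v^{1/3}$, and a fixed test function $w_1$ on $F_S^\times$, such that
\begin{align}
\label{dyadic}
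\Bigl|\sum_{\gamma\in\Gamma_X}w_1(c/R)I(\gamma)\Bigr|\geq1.
\end{align}

For $v\in S_1$ and $-d/a$ near $1$ we define
\begin{align}
\label{theta}
\Theta_v(\gamma)=\chi_v\Bigl(-\frac da\Bigr)\psi_v\Bigl(\frac{2T_v}{aq}\Bigr),\qquad q=\Bigl(-\frac da\Bigr)^{1/2}.
\end{align}

\begin{Lemma}
\label{lemma:stationary}
Let $v\in S_1$ and $|c|_v\asymp|R|_v$. Then $I_v(\gamma)=0$ unless $a/c$ and $-d/c$ are near $1$, and
$$
w_{1,v}(c/R)I_v(\gamma)=\|TR\|_v^{-1/2}\bigl(A_v(\gamma)\Theta_v(\gamma)+O(C^{-\eta})\bigr),
$$
where $A_v$ is slowly varying in $\gamma/R$ and is subject to the same support conditions.
\end{Lemma}

\begin{proof}
The first claim follows from \eqref{entries}, because $|c|_v\geq C^\eta$. We use the variable $j$ as in Lemma~\ref{lemma:local}. By \eqref{derivs} the phase is stationary when $x/x'=j^2$. By \eqref{entries} this says $aj^2-2j+d=0$. The only root near $1$ is
$$
j_0=\frac1a+q\Bigl(1+\frac1{(aq)^{2}}\Bigr)^{1/2}=q\exp\Bigl(\operatorname{arsinh}\frac1{aq}\Bigr).
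$$
So the oscillatory factor at the stationary point is
$$
\chi_v(j_0^2)=\Theta_v(\gamma)\,\psi_v\Bigl(2T_v\Bigl(\operatorname{arsinh}\frac1{aq}-\frac1{aq}\Bigr)\Bigr).
$$
The last factor is slowly varying, since the series in it begins in degree three and $|T|_v\approx|R|_v^3$. Up to $O(|c|_v^{-1})$, the values of $x$, $x'$, $j$, $h''$ at the stationary point are $-d/c$, $a/c$, $q$, $2c/(aq^3)$. These are slowly varying, and so are $c/R_0$ and the factor $\epsilon$. Now apply Lemma~\ref{lemma:osc} with $\lambda=T_v/c$.
\end{proof}

For $v\notin S_1$ we have $|T|_v\approx|R|_v\approx1$, and $I_v$ is slowly varying directly from its definition. At a place of $S_1$ all four entries of $\gamma$ have size $|R|_v$, so none of them is zero. The count in Lemma~\ref{lemma:trivial} shows that
\begin{align}
\label{count}
\#\{\gamma\in\Gamma_X:\ abcd\neq0,\ |\gamma/R|\lea1\}\lea\|R\|^2\approx C^{2/3}.
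\end{align}
As $\|TR\|^{1/2}\approx C^{2/3}$, the error terms of Lemma~\ref{lemma:stationary} contribute $O(C^{-\eta})$ to \eqref{dyadic}. With $\Theta=\prod_{v\in S_1}\Theta_v$ we have proved the following.

\begin{proposition}
\label{prop-1}
If Theorem~\ref{mthm} is false, then
\begin{align}
\label{large}
\Bigl|\sum_{\gamma\in\Gamma_X}A(\gamma)\Theta(\gamma)\Bigr|\gea C^{2/3},
\end{align}
where $A$ is slowly varying in $\gamma/R$. On the support of $A$ we have $|\gamma/R|\lea1$ and $|c|_v\asymp|R|_v$ for all $v$, and $a/c$, $-d/c$ are near $1$ at the places of $S_1$.
\end{proposition}

\section{Weyl differencing: the unbalanced range}

Suppose that $\xi\neq0$. We will show that the sum in \eqref{large} is $O(C^{2/3-\eta})$.

If $\xi>0$, put $\mathcal{L}=X^{-1}\mathfrak{n}$ and $\gamma_u=\bn(u)\gamma$. If $\xi<0$, put $\mathcal{L}=X\mathfrak{n}$ and $\gamma_u=\gamma\bar\bn(u)$. In both cases $\gamma\mapsto\gamma_u$ permutes $\Gamma_X$ for $u\in\mathcal{L}$, and the lattice $\mathcal{L}\subset F_S$ has a fundamental domain of diameter $\lea C^{-|\xi|/n}$. The shift fixes $d$ and replaces $a$ by $a(1+\vartheta u)$, where $\vartheta$ is $c/a$ or $b/a$. For $\gamma$ in the support of $A$ and $v\in S_1$ we have $|\vartheta|_v\asymp1$. For small $u$, \eqref{theta} gives
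$$
\Theta_v(\gamma_u)=\chi_v(-d/a)\,\psi_v(T_vf_v(u)),\qquad f_v(u)=-\log(1+\vartheta u)+\frac{2}{aq}(1+\vartheta u)^{-1/2}.
$$
As $|aq|_v\to\infty$, we have $|f_v^{(k)}(0)|_v\asymp1$ for every fixed $k\geq1$.

Let $v_0\in S_1$ be a place with $|T|_{v_0}=|T|$. Define $r$ by $|T|r^{k+1/2}=1$, where the fixed integer $k$ is so large that the above diameter is at most $r^{10}$. Let $\mathcal{U}$ be the set of $u\in\mathcal{L}$ with $|u|_{v_0}\leq r$ and $|u|_v\leq r^2$ for $v\neq v_0$. We denote averages over $\mathcal{U}$ by $\mathbb{E}$.

\begin{Lemma}
\label{lemma:weyl}
For $\gamma$ in the support of $A$ we have $\mathbb{E}_{u_1,\dots,u_k}\Theta(\gamma_{u_1+\dots+u_k})\ll C^{-\eta}$.
\end{Lemma}

\begin{proof}
Apply the Cauchy inequality once for each variable. The $2^k$-th power of the absolute value of the average is then at most an average over $u_i,u_i'\in\mathcal{U}$, in which each $f_v$ is replaced by its $k$-fold alternating difference. By Taylor expansion this difference is
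$$
f_v^{(k)}(0)\prod_{i}(u_i-u_i')+O\bigl(\max_i(|u_i|_v,|u_i'|_v)^{k+1}\bigr).
$$
After multiplication by $T_v$ the error term is $O(r^{1/2})$, and for $v\neq v_0$ so is the main term. We are left with
$$
\mathbb{E}\,\psi_{v_0}\Bigl(\lambda\prod_i(u_i-u_i')\Bigr)+O(r^{1/2}),\qquad |\lambda|_{v_0}r^k\asymp r^{-1/2}.
$$
The summand has Lipschitz constant $O(r^{-3/2})$. So, with an error $O(r)$, the average over $\mathcal{U}$ may be replaced by the average over the whole box. After rescaling, Lemma~\ref{lemma:osc}(i) shows that the latter is $O(r^\eta)$.
\end{proof}

In \eqref{large} we replace $\gamma$ by $\gamma_{u_1+\dots+u_k}$ and average over the $u_i$. The shift changes $A$ by $\lea r$. By \eqref{count} and Lemma~\ref{lemma:weyl} the sum is therefore $O(C^{2/3-\eta})$, contrary to \eqref{large}. We conclude:

\begin{proposition}
\label{prop-2}
In Proposition~\ref{prop-1} we have $\xi=0$.
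\end{proposition}

\section{Factorising the matrices: the balanced range}

In this section we turn \eqref{large} into a bilinear form (Proposition~\ref{prop-3}).

We now know that $|X|_v\approx1$ for all $v$. Conjugation by $\ba(X)$ does not change $a$, $d$ or $\Theta$. So after replacing $R$ by $R/X$ we may take the sum in \eqref{large} over $\Gamma$. On the support of $A$ we still have $|\gamma/R|\lea1$ and $|c|_v\asymp|R|_v$. For $v\in S_1$ we have $|a|_v\approx|R|_v$, and $-d/a$ is near $1$.

Choose $Q\in F_S^\times$ with $|Q|_v^2\asymp|R|_v$, so that $\|Q\|\approx C^{1/6}$. The entries of a matrix $\gamma_i$ are denoted $a_i,b_i,c_i,d_i$.

\begin{Lemma}
\label{lemma:factor}
Let $1\leq L\lea1$. Apart from $O(\|R\|^2/L)$ pairs $(c,\;a\bmod c)$, every $\gamma\in SL(2,\OO)$ with $|c|_v\asymp|R|_v$ for all $v$ can be written $\gamma=\gamma_1\gamma_2$, with $\gamma_i\in SL(2,\OO)$ and
$$
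|Q|_v/L\leq|c_1|_v,|c_2|_v\ll|Q|_v,\qquad |d_1|_v,|a_2|_v\ll L|Q|_v\qquad(v\in S).
$$
\end{Lemma}

\begin{proof}
By Minkowski's theorem there is a non-zero pair $(a_1,c_1)\in\OO^2$ such that $c_1$ and $c_2=a_1c-c_1a$ are $\ll|Q|_v$ at every place. The ideal $(a_1,c_1)$ has a generator which is $\gg1$ at every place, so we may assume that the pair is coprime. We have $c_1\neq0$, as otherwise $\|c\|\ll\|Q\|$. Complete the pair to a matrix $\gamma_1$ with $|d_1/c_1|\ll1$, and put $\gamma_2=\gamma_1^{-1}\gamma$. Its lower left entry is $c_2$, and $a_2=(c-d_1c_2)/c_1$. So it only remains to secure the lower bounds.

If one of them fails, then $|c_1|_v\leq|Q'|_v$ and $|c_2|_v\leq|Q''|_v$ for all $v$, where $(Q',Q'')$ is one of $O(1)$ pairs with
$$
\|Q'Q''\|\ll\|R\|/L,\qquad \|Q'\|\approx\|Q''\|\approx\|Q\|.
$$
The fraction $a/c$ then lies in a box about $a_1/c_1$ of volume $Y\asymp\|Q''\|/\|Rc_1\|\gea\|R\|^{-1}$. Two distinct fractions $a/c$ differ by an element of norm $\gg\|R\|^{-2}$, and a fraction determines $c$ up to $O(1)$ units. So the box accounts for $O(Y\|R\|^2)$ pairs. We sum over the $\|c_1\|$ classes $a_1\bmod c_1$, and over the $O(\|Q'\|)$ values of $c_1$. The lemma follows.
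\end{proof}

Each pair $(c,\;a\bmod c)$ comes from $\lea1$ matrices in the support of $A$. So we can choose $L=C^{o(1)}$, tending to infinity, such that the exceptional matrices contribute less than half of \eqref{large} in absolute value.

Next we share each $\gamma$ among its factorisations. Let $p$ be the row $(c_1,d_1)/Q$ and let $p'$ be the column $(a_2,c_2)/Q$. Take a slowly varying function $W_0(p,p')$ with values in $[0,1]$, which equals $1$ when
$$
|p|,|p'|\leq L^2,\qquad |c_1/Q|_v,\;|c_2/Q|_v\geq1/L\quad(v\in S),
$$
and which vanishes unless these conditions hold with $2L$ in place of $L$. Put
$$
N(p,p')=\sum_{\sigma\in SL(2,\OO)}W_0(p\sigma,\sigma^{-1}p'),\qquad W=\frac{W_0}{\max(1,N)}.
$$
Then $\sum_{\gamma_1\gamma_2=\gamma}W(p,p')$ lies in $[0,1]$, and it equals $1$ unless $\gamma$ is exceptional. The matrix with rows $p$ and $(-c_2,a_2)/Q$ has determinant $c/Q^2$, which is $\asymp1$ at each place, and $\sigma$ acts on it by right multiplication. So for $|p|,|p'|\lea1$ only the $\lea1$ matrices with $|\sigma|\lea1$ contribute to $N$. Thus $A'=A(\gamma_1\gamma_2)W(p,p')$ is slowly varying in $(\gamma_1/Q,\gamma_2/Q)$, and
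\begin{align}
\label{large-2}
\Bigl|\mathop{\sum\sum}_{\substack{\gamma_1,\gamma_2\in SL(2,\OO)\\ \gamma_1\gamma_2\in\Gamma}}A'(\gamma_1,\gamma_2)\Theta(\gamma_1\gamma_2)\Bigr|\gea C^{2/3}.
\end{align}

We have $a_1=(c_2+c_1a)/c$ and $d_2=(c_1+c_2d)/c$. So on the support of $A'$ we have $|\gamma_i/Q|\lea1$ and $|c_i|_v\approx|Q|_v$ for all $v$, and also $|a_1|_v\approx|d_2|_v\approx|Q|_v$ for $v\in S_1$. There are $\lea\|Q\|^2\approx C^{1/3}$ such matrices $\gamma_i$, since the bottom row determines $a_i$ modulo $c_i$.

At the places of $S_1$ we put
$$
e_1=\frac1{2a_1c_1},\quad e_2=\frac1{2c_2d_2},\quad\alpha_1=\frac{d_1}{c_1}-e_1,\quad\alpha_2=\frac{a_2}{c_2}-e_2,\quad u=\alpha_1+\alpha_2.
$$
Then $|e_i|_v\approx|R|_v^{-1}$, and $c=c_1c_2(u+e_1+e_2)$ shows that $|u|_v\approx1$.

\begin{Lemma}
\label{lemma:phase}
For $v\in S_1$ and $(\gamma_1,\gamma_2)$ close to the support of $A'$, the value $\Theta_v(\gamma_1\gamma_2)$ is a slowly varying function times
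$$
\chi_v\Bigl(-\frac{c_1}{a_1}\Bigr)\chi_v\Bigl(\frac{d_2}{c_2}\Bigr)\psi_v\Bigl(\frac{2T_v(e_1-e_2+2e_3)}{u}\Bigr).
$$
Here $e_3\in F_v$ satisfies $e_3^2=-e_1e_2$, and $Re_3$ is slowly varying.
\end{Lemma}

\begin{proof}
Put $e=(e_1-e_2)/u$. As $b_1/a_1=\alpha_1-e_1$ and $b_2/d_2=\alpha_2-e_2$, multiplying out gives
$$
a=a_1c_2u(1-e),\qquad d=c_1d_2u(1+e).
$$
Define $e_3=u(1-e^2)^{1/2}/(2aq)$. Since $(aq)^2=-ad=-u^2(1-e^2)/(4e_1e_2)$, we get $e_3^2=-e_1e_2$. By \eqref{theta}, the quotient of $\Theta_v$ by the displayed expression is
$$
\psi_v\Bigl(2T_v(\operatorname{artanh}e-e)+\frac{2T_v}{aq}\bigl(1-(1-e^2)^{1/2}\bigr)\Bigr).
$$
The argument is $T_v$ times a power series in $e$ and $1/(aq)$ beginning in degree three. It is slowly varying, because $Re$ and $R/(aq)$ are and $|T|_v\approx|R|_v^3$.
\end{proof}

We absorb the slowly varying factors into $A'$. Cut the ranges of $\gamma_1/Q$ and $\gamma_2/Q$ into cells of diameter $C^{-o(1)}$, so small that freezing $A'$ on each pair of cells changes \eqref{large-2} by less than a half. We also split the $\gamma_i$ into classes modulo $\mathfrak{n}$. There are $\lea1$ pairs of pieces. So for one pair $\mathcal{G}_1\times\mathcal{G}_2$, the product over $S_1$ of the expressions in Lemma~\ref{lemma:phase} has sum $\gea C^{2/3}$.

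Let $e_i^0$ be the values of the $e_i$ at one point of $\mathcal{G}_1\times\mathcal{G}_2$. The cells may be taken so small that each $e_i/e_i^0$ is near $1$. Put
$$
\beta_1=\Bigl(\frac{e_1}{e_1^0}\Bigr)^{1/2},\qquad\beta_2=\frac{e_3^0}{e_1^0}\Bigl(\frac{e_2}{e_2^0}\Bigr)^{1/2},\qquad V=2Te_1^0.
$$
Then $e_1=e_1^0\beta_1^2$, $e_2=-e_1^0\beta_2^2$ and $e_3=e_1^0\beta_1\beta_2$. (The sign in the last equation is right because both sides are close to $e_3^0$.) The phase is therefore $V(\beta_1+\beta_2)^2/(\alpha_1+\alpha_2)$, and $(\alpha_i,\beta_i)$ depends on $\gamma_i$ alone.

Let $K=\prod_{v\in S_1}F_v$, $m=\sum_{v\in S_1}n_v$ and $\kappa=1/(30m)$. Let $\mu_i$ be $C^{-1/3}$ times the image in $K^2$ of the counting measure on $\mathcal{G}_i$ under $\gamma_i\mapsto(\alpha_i,\beta_i)$.

\begin{Lemma}
\label{lemma:spacing}
Every ball of radius $C^{-\kappa}$ in $K^2$ has $\mu_i$-measure $\lea C^{-2m\kappa}$.
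\end{Lemma}

\begin{proof}
Put $Y=C^{m\kappa}=C^{1/30}$. Fix $c_i$, for which there are $\lea C^{1/6}$ choices, each of norm $\approx C^{1/6}$. Since $\beta_i$ determines $e_i$, the ball confines $a_i/c_i$ and $d_i/c_i$ to two boxes in $F_S$. Their radii are $\approx C^{-\kappa}$ at $S_1$ and $\approx1$ at the other places. Majorise the boxes by functions whose Fourier transforms are $\lea1/Y$ and are supported in boxes about the origin of volume $\lea Y$. By Poisson summation the number of pairs with $a_id_i\equiv1\bmod c_i$ is
$$
\lea Y^{-2}\sum_{h,k}|\mathrm{Kl}(h,k;c_i)|,
$$
where $\mathrm{Kl}$ is the Kloosterman sum, and $h$, $k$ each run over $\lea Y$ elements of $\OO$ of norm $\lea Y$. The Weil bound over number fields (see \cite{BrM}) states that $\mathrm{Kl}(h,k;c)\ll\|c\|^{1/2+\varepsilon}\|\gcd(h,k,c)\|^{1/2}$. Using it for $(h,k)\neq(0,0)$ we get
$$
\lea Y^{-2}C^{1/6}+Y^{1/2}C^{1/12}\ll Y^{-2}C^{1/6}.
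$$
Summing over $c_i$ completes the proof.
\end{proof}

We collect the outcome of this section.

\begin{proposition}
\label{prop-3}
If Theorem~\ref{mthm} is false, then there are measures $\mu_1,\mu_2$ on $K^2$, functions $f_1,f_2$ bounded by $1$, and $V\in K^\times$, such that
\begin{enumerate}
\item[(a)] $|V|\approx C^{\nu}$ for a constant $0<\nu<1$;
\item[(b)] $|\alpha_i|,|\beta_i|\lea1$ and $|\alpha_1+\alpha_2|_v\approx1$ for all $v\in S_1$ on the supports;
\item[(c)] every ball of radius $C^{-\kappa}$ has $\mu_i$-measure $\lea C^{-2m\kappa}$;
\end{enumerate}
and such that the bilinear form
$$
\mathcal{B}=\iint f_1(\alpha_1,\beta_1)f_2(\alpha_2,\beta_2)\,\psi\Bigl(V\frac{(\beta_1+\beta_2)^2}{\alpha_1+\alpha_2}\Bigr)\dd\mu_1\dd\mu_2
$$
satisfies $|\mathcal{B}|\gea1$.
\end{proposition}

\section{The final bilinear problem}

We will show that (a), (b) and (c) alone force $\mathcal{B}\ll C^{-\eta}$. Notice that the frequency $V$ may be far larger than the reciprocal of the scale in (c). The idea is to expand the phase into very many Taylor terms. A bounded number of them oscillate too fast for (c) to control, and the gain from the others outweighs this loss.

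Let $0<\varepsilon<\kappa/2$ be a constant to be chosen, and put
$$
r=C^{-\varepsilon},\qquad J=\lceil1/\varepsilon\rceil,\qquad\sigma_*=C^{-\kappa/2},\qquad\rho=(\sigma_*/r)^{1/J}.
$$
Cut the range of each $\alpha_i$ into $\lea r^{-m}$ pieces. For a pair of pieces, pick points $\alpha_i^0$ in them and set
$$
u_0=\alpha_1^0+\alpha_2^0,\qquad s_i=\frac{\alpha_i-\alpha_i^0}{u_0+\alpha_i-\alpha_i^0}.
$$
By (b) the pieces can be taken so small that $|s_i|\leq r$. One checks that
$$
\frac{u_0}{\alpha_1+\alpha_2}=\frac{(1-s_1)(1-s_2)}{1-s_1s_2}.
$$
We absorb $u_0$ into $V$, and we rescale $\beta_1,\beta_2$ by a common factor so that $|\beta_i|\leq1$. Conditions (a) and (c) still hold in the coordinates $z=(s,\beta)$. Up to $O(C^{-1})$ the phase is now
\begin{align}
\label{linear}
V\sum_{i=0}^2\sum_{j=0}^J\binom2i x_{ij}(z_1)\,x_{2-i,j}(z_2),\qquad x_{ij}(z)=(1-s)\beta^is^j.
\end{align}
Let $\mu_i'$ be $r^{-m}$ times the restriction of $\mu_i$ to the chosen piece, and let $\mathcal{B}'$ be the bilinear form with the measures $\mu_i'$ and the phase \eqref{linear}. It is enough to show that $\mathcal{B}'\ll C^{-\eta}$, uniformly in the pair of pieces.

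Write $\bx=(x_{ij})$, and put
$$
p_{vj}=\min\bigl(r^j,\,|V|_v^{-1}r^{-j}\bigr),\qquad\Pi(\sigma)=\prod_{v\in S_1}\prod_{j=0}^J\max(p_{vj},\sigma^j)^{3n_v},\qquad\Pi_0=\prod_{v,j}p_{vj}^{3n_v}.
$$
Let $\mathcal{R}$ be the box $|x_{ij}|_v\leq p_{vj}$. Its volume is $\asymp\Pi_0$. Since $p_{vj}/r^j$ is non-decreasing in $j$, the binomial theorem gives the following. For $|s_0|\leq r$, the linear change of coordinates
\begin{align}
\label{shift}
(1-s)\beta^is^j\longmapsto(1-s)\beta^i(s-s_0)^j
\end{align}
maps $\mathcal{R}$ into a bounded multiple of itself.

By dilating fixed Schwartz functions we choose a function $h(\zeta)$ of the dual variable $\zeta=(\zeta_{ij})$ with three properties. First, $|h|\geq1$ on a sufficiently large constant multiple of the box $|\zeta_{ij}|_v\leq1/p_{vj}$. Second, $\hat h$ is supported in a bounded multiple of $\mathcal{R}$. Third, $\omega=\Pi_0|h|^2$ has integral $O(1)$.

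Let $\mu$ be the restriction of $\mu_1$ or $\mu_2$ to its piece. Let $\sigma_*\leq\sigma\leq r$, and let $E$ be a subset of $\{|s|\leq r\}$ which lies in a ball of radius $\sigma$. Write $\mu_E$ for $\sigma^{-m}$ times the restriction of $\mu$ to $s\in E$. By (c) its mass is $\lea1$. We define the mean values
$$
\mathcal{J}_k(\sigma)=\sup_{\mu,E}\int|\hat\mu_E(\zeta)|^{2k}\omega(\zeta)\dd\zeta,\qquad\hat\mu_E(\zeta)=\int\psi(\zeta\cdot\bx(z))\dd\mu_E(z).
$$
The next lemma is our version of the recursion in Vinogradov's mean value theorem.

\begin{Lemma}
\label{lemma:vinogradov}
There is an integer $N$, depending only on $J$ and $K$, such that for fixed $k\geq1$ and $\sigma_*/\rho\leq\sigma\leq r$ we have
$$
\mathcal{J}_{k+N}(\sigma)\lea\frac{\Pi(\sigma\rho)}{\Pi(\sigma)}\,\mathcal{J}_k(\sigma\rho).
$$
\end{Lemma}

\begin{proof}
Divide $E$ into $O(\rho^{-m})$ sets $E'$, each lying in a ball of radius $\sigma\rho$. Then $\mu_E=\rho^m\sum\mu_{E'}$. By H\"older's inequality it is enough to bound, for each $E'$,
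\begin{align}
\label{mixed}
\int|\hat\mu_E|^{2N}|\hat\mu_{E'}|^{2k}\omega\dd\zeta=\int\Bigl(\int\psi(\zeta\cdot Z)|\hat\mu_{E'}(\zeta)|^{2k}\omega(\zeta)\dd\zeta\Bigr)\dd\mu_E^{\otimes2N},
\end{align}
where $Z=\sum_{l=1}^{2N}(-1)^l\bx(z_l)$. The inner integral is at most $\mathcal{J}_k(\sigma\rho)$ in absolute value. It vanishes unless $Z+Z'$ lies in a bounded multiple of $\mathcal{R}$, for some alternating sum $Z'$ of $2k$ vectors $\bx(z')$ with $s'\in E'$.

Pick $s_0\in E'$ and apply \eqref{shift}. The new coordinates of $Z'$ are $O((\sigma\rho)^j)$. Write $s_l=s_0+\lambda t_l$, where $\lambda\in K$ has $|\lambda|_v\asymp\sigma$ for all $v$, so that $|t_l|\ll1$. It follows that the inner integral vanishes unless, for all $v$, $i$ and $j$,
\begin{align}
\label{system}
\Bigl|\sum_{l=1}^{2N}(-1)^l(1-s_0-\lambda t_l)\beta_l^it_l^j\Bigr|_v\ll\delta_{vj}:=\frac{\max(p_{vj},(\sigma\rho)^j)}{\max(p_{vj},\sigma^j)}.
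\end{align}
(If $p_{vj}\geq\sigma^j$ this is the trivial bound.) We have $\delta_{v0}=1$ and $\prod\delta_{vj}^{3n_v}=\Pi(\sigma\rho)/\Pi(\sigma)$. So we must show that the solutions of \eqref{system} have $\mu_E^{\otimes2N}$-measure $\lea\prod_{v}\prod_{j\geq1}\delta_{vj}^{3n_v}$.

We have $\sigma\rho^J\geq C^{-\kappa}$. So by (c), a ball of radius $\rho^J$ in the variables $(t,\beta)$ has $\mu_E$-measure $\lea\sigma^{-m}(\sigma\rho^J)^m\rho^{Jm}=\rho^{2Jm}$. Since $\delta_{vj}\geq\rho^J$, moving the points by $O(\rho^J)$ affects only the implied constant in \eqref{system}. We may therefore replace $\mu_E$ by the Haar measure on a fixed ball in $K^2$, and then treat the places one at a time.

For $j\geq1$ and $y_{ij}\in F_v$, the polynomial $(1-s_0-\lambda t)\sum y_{ij}\beta^it^j$ has a non-constant coefficient of size $\gg|y|$, because $s_0$ and $\lambda$ tend to zero. Consider the joint distribution of the sums in \eqref{system} with $j\geq1$. By Lemma~\ref{lemma:osc}(i) its Fourier transform is $O((1+|y|)^{-2N\eta})$. For large $N$ this is integrable, so the distribution has bounded density. The lemma follows.
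\end{proof}

Trivially $\mathcal{J}_1(\sigma_*)\lea1$. Fix $k=1+JN$. Since $r\rho^J=\sigma_*$, applying the lemma $J$ times gives
\begin{align}
\label{mean}
\mathcal{J}_k(r)\lea\Pi(\sigma_*)/\Pi(r).
\end{align}
We pass from the mean value to the bilinear form as in Vinogradov's method, or in the double large sieve of \cite{BI}.

\begin{Lemma}
\label{lemma:sieve}
We have
$$
|\mathcal{B}'|^{4k^2}\lea\frac{\Pi(r)}{\Pi_0}\,\mathcal{J}_k(r)^2.
$$
\end{Lemma}

\begin{proof}
Apply H\"older's inequality in $z_1$ with exponent $2k$ and expand the power. Then apply it with the same exponent in the resulting $2k$ copies of $z_2$. This removes $f_1$ and $f_2$, and gives
$$
|\mathcal{B}'|^{4k^2}\lea\int|\hat\mu_1'(\zeta)|^{2k}\dd\mu^*(\zeta).
$$
Here $\mu^*$ is the image of $(\mu_2')^{\otimes2k}$ under $\zeta_{ij}=V\binom2iZ_{2-i,j}$, with $Z=\sum_{l=1}^{2k}(-1)^l\bx(z_l)$. On its support $|\zeta_{ij}|_v\ll|V|_vr^j\leq1/p_{vj}$. So the integral is at most $\int|\Psi|^2\dd\mu^*$, where $\Psi=(\hat\mu_1')^kh$.

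The Fourier transform of $\Psi$ is supported in a box $|x_{ij}|\ll r^j$. Thus $\Psi=\Psi*\Omega$, where $\Omega$ is an $L^1$-normalised Schwartz function adapted to the box $\mathcal{Q}=\{|\zeta_{ij}|\leq r^{-j}\}$. This box has volume $\asymp1/\Pi(r)$. By the Cauchy inequality $|\Psi|^2\ll|\Psi|^2*|\Omega|$, and so
$$
\int|\Psi|^2\dd\mu^*\ll\Pi(r)\sup_\zeta\mu^*(\zeta+\mathcal{Q})\int|\Psi|^2\dd\zeta\leq\frac{\Pi(r)}{\Pi_0}\,\mathcal{J}_k(r)\sup_\zeta\mu^*(\zeta+\mathcal{Q}).
$$
We always have $|Z_{ij}|\ll r^j$. So a translate of $\mathcal{Q}$ confines $Z$ to a translate of a bounded multiple of $\mathcal{R}$. We majorise this set by a function whose Fourier transform is $O(\Pi_0)$ and is supported where $|h|\geq1$. This gives $\mu^*(\zeta+\mathcal{Q})\ll\int|\hat\mu_2'|^{2k}\omega\leq\mathcal{J}_k(r)$.
\end{proof}

Combining Lemma~\ref{lemma:sieve} with \eqref{mean} we get
$$
|\mathcal{B}'|^{4k^2}\lea\Bigl(\frac{\Pi(\sigma_*)}{\Pi_0}\Bigr)^2\,\frac{\Pi_0}{\Pi(r)}.
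$$
The first factor has a bound which does not depend on $\varepsilon$. Indeed $\sigma_*\leq r$ and $|V|\leq C$, so
$$
\frac{\Pi(\sigma_*)}{\Pi_0}\leq\prod_{j\geq0}\max(1,C\sigma_*^j)^{3m}\leq C^{3m(1+2/\kappa)}.
$$
For the second factor, take a place with $|V|_v=|V|$. By (a) we have $r^j/p_{vj}\geq|V|r^{2j}\geq C^{\nu/2}$ for $0\leq j\leq\nu/(5\varepsilon)$. Hence
$$
\Pi(r)/\Pi_0\geq C^{\nu^2/(10\varepsilon)}.
$$
Choosing $\varepsilon$ small in terms of $\nu$, $m$ and $\kappa$, we obtain $|\mathcal{B}'|^{4k^2}\lea C^{-1}$. We have thus proved the following.

\begin{proposition}
\label{prop-4}
Suppose that $\mu_1$, $\mu_2$ and $V$ satisfy the conditions (a), (b) and (c) of Proposition~\ref{prop-3}. Then there is an $\eta>0$ such that $\mathcal{B}\ll C^{-\eta}$ for all $f_1$, $f_2$ bounded by $1$.
\end{proposition}

This contradicts the lower bound in Proposition~\ref{prop-3}, and Theorem~\ref{mthm} is proved.

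\end{document}
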